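\documentclass[12pt,draftcls,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\def\Prob{\mathbb P}
\def\E{\mathbb E}
\def\mi{\mathbb I}
\def\ent{\mathbb H}
\def\F{\mathbb F}
\def\cA{\mathcal A}
\def\cJ{\mathcal J}
\def\cL{\mathcal L}
\def\cP{\mathcal P}
\def\ind{\mathbf 1}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}

\title{Two-Multicast Channel with Confidential Messages: A Larger Inner Bound and Uncomputability of the Secrecy Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Secure delivery from distributed storage leads to a channel in which two transmitters send confidential messages to the same two receivers while an eavesdropper listens. We enlarge the inner bounds of ZivariFard, Bloch, and Nosratinia for this channel by letting both transmitters bin with a common linear map. On a ternary example the new region contains positive rates, whereas the earlier regions contain none. We then show that no algorithm approximates the secrecy sum capacity to within a fixed additive error. This holds already with one receiver, that is, for the two-user discrete memoryless multiple-access wiretap channel. It rules out single-letter and finite-letter characterizations with computable cardinality bounds. The proof determines the sum capacity of a family of linear channels to second order in a small parameter, using the entropic polynomial Freiman--Ruzsa theorem. The second-order term encodes the undecidable problem behind the disproof of the Aldous--Lyons conjecture.
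\end{abstract}

\section{Introduction}

We consider two transmitters whose independent messages must both reach two receivers and stay hidden from an eavesdropper. The model describes confidential reading from a distributed cache, and it can also be viewed as a multiple-access wiretap channel (MAC-WTC) whose main channel has two possible states. ZivariFard, Bloch, and Nosratinia gave an inner bound under weak secrecy~\cite[Theorem~1]{ZBN} and one containing it under strong secrecy~\cite[Theorem~6]{ZBN}. They left the secrecy capacity region open in general.

This paper approaches that region in two steps. In Section~\ref{sec:inner} we add to the scheme of~\cite{ZBN} a layer in which both transmitters use the same linear binning map. The receivers decode only the sum of two sequences, so the randomness of the two encoders costs them the rate of one. The resulting region (Theorem~\ref{thm:inner}) contains both regions of~\cite{ZBN}, and it can be nontrivial when they are not (Theorem~\ref{thm:example}).

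The second step asks whether further improvements can end in a formula for the capacity region. In Section~\ref{sec:outer} we give inner and outer bounds for a family of channels over $\F_5$ that agree to second order in a small parameter (Theorem~\ref{thm:expansion}). The second-order coefficient measures how well three families of vectors can be made to overlap. In Section~\ref{sec:uncomputable} we show that this coefficient cannot be computed. Hence the secrecy sum capacity cannot be approximated (Theorem~\ref{thm:main}), and the region has no finite-letter description (Corollary~\ref{cor:formula}).

Both parts rest on the alignment of the encoders' randomness at the receiver. In the first part alignment is a coding technique, and in the second we prove that every nearly optimal code uses it. The second part relies on two deep results of other authors, stated as Facts~\ref{fact:pfr} and~\ref{fact:tests}.

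The closest earlier work is the following. The bounds of~\cite{ZBN} extend those of Chia and El~Gamal~\cite{CE} and of Yassaee \emph{et al.}~\cite{OSRB}, whose method of output statistics of random binning we also follow. Random coding regions for the MAC-WTC appear in~\cite{TY,YA,FBS,XWC}; see~\cite{ZW} for a recent account. Decoding a sum by means of a common linear code goes back to K\"orner and Marton~\cite{KM} and to Nazer and Gastpar~\cite{NG}. For Gaussian channels, structured codes were applied to secrecy by He and Yener~\cite{HY}, and alignment by Xie and Ulukus~\cite{XU} and Mukherjee \emph{et al.}~\cite{MXU}. The alignment pattern in Section~\ref{sec:outer} and the first inequalities in Appendix~\ref{app:rigid} adapt the proof in~\cite{XU} that the two-user Gaussian MAC-WTC has $2/3$ secure degrees of freedom.

K\"orner~\cite{Korner} proposed computability as the content of a single-letter characterization. Capacity is known to be uncomputable for channels with memory~\cite{EP}, and Agarwal~\cite{Agarwal} asked about memoryless networks. Undecidability is also known for network coding and related entropy problems~\cite{Li,KY,Yashfe}. Those results concern exact feasibility with an unbounded number of nodes or variables; we borrow from~\cite{KY} the encoding of a group law by three families of equalities. Nonlocal games were embedded in multiple-access channels in~\cite{LALS}, and Marton's broadcast bound was recently shown to be suboptimal~\cite{HLL}. We know of no earlier proof that the vanishing-error capacity of a classical memoryless network with a fixed number of terminals is uncomputable.

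\section{Preliminaries}

All alphabets are finite, $[n]=\{1,\dots,n\}$, and $\ent$ and $\mi$ denote entropy and mutual information. The channel $p(y_1,y_2,z|x_1,x_2)$ is memoryless and has no feedback. The MAC-WTC is the case $Y_1=Y_2$.

\begin{definition}
A code of length $n$ and rates $(R_1,R_2)$ has independent uniform messages $W_1,W_2$ with $\ent(W_k)\ge nR_k$, two independently randomized encoders $p(x_k^n|w_k)$, and two decoders. Decoder $j$ estimates $W=(W_1,W_2)$ from $Y_j^n$.
\end{definition}

\begin{definition}
A rate pair is achievable under weak secrecy if some sequence of codes has vanishing error probability at both decoders and $\mi(W;Z^n)=o(n)$. Strong secrecy requires $\mi(W;Z^n)\to0$. The secrecy capacity region is the closure of the set of achievable pairs, and $C_\Sigma$ is the maximum of $R_1+R_2$ over it.
\end{definition}

We prove achievability under strong secrecy and converses under weak secrecy, so all results hold for both.

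Let $O$ be a random set of indices that is independent of $(V,V')$ and contains each index with probability $p$. Then we have Shearer's inequality,
\begin{equation}\label{eq:shearer}
\ent(V_O|V',O)\ \ge\ \sum_t p\,\ent(V_t|V^{t-1},V')\ =\ p\,\ent(V|V').
\end{equation}
For independent random vectors put $\Delta[X;X']=\ent(X+X')-\frac12\ent(X)-\frac12\ent(X')$. The first fact is the entropic polynomial Freiman--Ruzsa theorem over $\F_5$.

\begin{fact}[{Gowers, Green, Manners, and Tao~\cite[Theorem~1.3]{GGMT}}]\label{fact:pfr}
There is an absolute constant $c_0$ with the following property. For independent $X,X'$ in a finite $\F_5$-vector space, there is a subspace $N$ such that an independent $U$ uniform on $N$ satisfies
$\max\{\Delta[X;U],\Delta[X';U]\}\le c_0\Delta[X;X']$.
\end{fact}

Let $K$ be a finite subset of a finitely generated free group and $\mathcal D$ a family of subsets of $K$. Given an action $\pi$ of the group on a finite nonempty set, a point $\omega$ is \emph{rejected} if $\{w\in K:\pi_w\omega=\omega\}\notin\mathcal D$.

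\begin{fact}[{Bowen, Chapman, Lubotzky, and Vidick~\cite{BCLV,BCV}}]\label{fact:tests}
An algorithm computes from a Turing machine a pair $(K,\mathcal D)$ and a rational $\lambda>0$ with the following property. The infimum, over finite actions, of the fraction of rejected points is $0$ if the machine halts and at least $\lambda$ otherwise.
\end{fact}

Fact~\ref{fact:tests} composes~\cite[Theorem~1.1]{BCV}, a strengthening of $\mathsf{MIP}^*=\mathsf{RE}$~\cite{MIP}, with the reduction from games to subgroup tests in~\cite{BCLV}. A test there is a distribution on finitely many pairs $(K_i,\mathcal D_i)$, and the supremum of its acceptance probability is $1$ or at most $1-\lambda$. The form above follows by putting $K=\bigcup K_i$ and rejecting a point when any pair of positive probability rejects it.

\section{Achievable Rate Region under Strong Secrecy}\label{sec:inner}

We first record a form of the leftover hash lemma that allows dependent bin indices. It plays the role of~\cite[Theorem~1]{OSRB}. Each way in which two sequences can be unusually likely to share a bin contributes one term.

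\begin{lemma}\label{lem:hash}
Let $h$ be a random map into a set of size $N$, independent of $(T,Z)$. Suppose that functions $f_l$ and numbers $N_l\ge0$ satisfy
$N\,\Prob(h(t)=h(t'))\le1+\sum_lN_l\ind\{f_l(t)=f_l(t')\}$ for all $t,t'$. Then
\[
\log N-\ent(h(T)|Z,h)\le\sum_l\E\log\big(1+N_l\,p(f_l(T)|Z)\big).
\]
\end{lemma}

See Appendix~\ref{app:hash} for the proof.

Call the six symbols in $\cL=\{U_0,U_1,U_2,V_0,V_1,V_2\}$ \emph{layers}, and let $\cL_j=\{U_0,U_j,V_0,V_j\}$. A set of layers is \emph{rooted} if it contains $U_0$ whenever it contains $U_1$ or $U_2$, and likewise for $V$. The empty set is rooted. For $A,B$ in a finite field $\F$ and a subspace $\Lambda\subseteq\F^2$, let $\Lambda(A,B)=(\alpha A+\beta B)_{(\alpha,\beta)\in\Lambda}$.

\begin{theorem}\label{thm:inner}
Fix a finite field $\F$ and a distribution
\[
p(q)\,p(u_0,u_1,u_2,a,x_1|q)\,p(v_0,v_1,v_2,b,x_2|q)\,p(y_1,y_2,z|x_1,x_2)
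\]
with $A,B\in\F$. For rates $R_k',R_k''\ge0$ and real numbers $(s_L)_{L\in\cL}$, put
\begin{gather*}
s(\cJ)=\sum_{L\in\cJ}s_L,\qquad R'(\cJ)=R_1'\ind\{U_0\in\cJ\}+R_2'\ind\{V_0\in\cJ\},\\
\rho=R_1''+R_2''+\max_j\ent(A+B|Q,Y_j).
\end{gather*}
Suppose that
\begin{equation}\label{eq:dec}
s(\cL_j\setminus\cJ)\ge\ent(\cL_j|\cJ,A+B,Q,Y_j)
\end{equation}
for $j=1,2$ and all rooted $\cJ\subseteq\cL_j$ with $\{U_0,V_0\}\not\subseteq\cJ$, and that
\begin{equation}\label{eq:sec}
s(\cJ)+R'(\cJ)+\rho\dim\Lambda\le\ent(\cJ,\Lambda(A,B)|Q,Z)
\end{equation}
for all rooted $\cJ\subseteq\cL$ and all subspaces $\Lambda\subseteq\F^2$. Then $(R_1'+R_1'',R_2'+R_2'')$ lies in the secrecy capacity region.
\end{theorem}

The scheme combines superposition binning, indirect decoding, and a common linear map. It is analyzed in Appendix~\ref{app:inner}.

\begin{remark}
Theorem~\ref{thm:inner} contains both inner bounds of~\cite{ZBN}. Take $A=B=0$ and $R_1''=R_2''=0$. The region of~\cite[Theorem~6]{ZBN} is obtained there by eliminating the bin rates $s_L$ from~\eqref{eq:dec} and from
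\[
s(\cJ_0)+R'(\cJ_0)\le\ent(\cJ_0|Q,Z),\qquad s(\cJ_1)\le\ent(\cJ_1|U_0,V_0,Q,Z),
\]
where $\cJ_0\subseteq\{U_0,V_0\}$ and $\cJ_1\subseteq\{U_1,U_2,V_1,V_2\}$. The sum of these two inequalities implies~\eqref{eq:sec} for $\cJ_0\cup\cJ_1$. That region in turn contains the region of~\cite[Theorem~1]{ZBN}, as shown in~\cite[Section~VI]{ZBN}.
\end{remark}

\begin{corollary}\label{cor:aligned}
The secrecy capacity region contains all non-negative pairs with
\[
R_1+R_2\le\min\Big\{\tfrac12\ent(A,B|Z),\min_{(\alpha,\beta)\ne0}\ent(\alpha A+\beta B|Z)\Big\}-\max_j\ent(A+B|Y_j)
\]
for some $p(a,x_1)p(b,x_2)$.
\end{corollary}
\begin{proof}
Make $Q$ and all six layers constant, and set $s_L=R_k'=0$.
\end{proof}

\emph{Example (Ternary Switch Model):}
Let $X_1,X_2\in\F_3$ and $Y_1=Y_2=Y=X_1+X_2+E$, where the noise $E$ has pmf $(0.4,0.3,0.3)$. An independent switch, whose position the eavesdropper knows, shows it $X_1+X_2$ with probability $1/120$, shows it $X_1-X_2$ with probability $1/120$, and otherwise shows it nothing.

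\begin{theorem}\label{thm:example}
For the ternary switch model, the region of Theorem~\ref{thm:inner} contains all non-negative pairs with $R_1+R_2\le8\times10^{-4}$ bits. However,
\begin{equation}\label{eq:zero}
\mi(U,V;Y|Q)-\mi(U,V;Z|Q)\le0
\end{equation}
for all $p(q)p(u,x_1|q)p(v,x_2|q)$. Consequently the regions of~\cite[Theorems~1 and~6]{ZBN} and of~\cite{YA,FBS} contain no pair with $R_1+R_2>0$.
\end{theorem}

\begin{proof}
With $A=X_1$ and $B=X_2$ uniform, Corollary~\ref{cor:aligned} gives the sum rate $\frac{119}{120}\log_23-\ent(E)=0.000803\ldots$ bits.

Let $\varphi(r,p)=\ent(Y)-\ent(Z)$, in nats, for independent inputs with pmfs $r$ and $p$. Let $r$ be positive and let $f$ be a real function on $\F_3$ with sum zero. Put $\check p(x)=p(-x)$, $g=f*p$, and $\check g=f*\check p$, where $*$ is convolution. Parseval's identity gives $\|g\|_2=\|\check g\|_2$. Since $g$ sums to zero, every positive pmf $\nu$ satisfies $\sum g^2/\nu\ge\|g\|_1^2\ge2\|g\|_2^2$, and the same holds for $\check g$. The second derivative of $\varphi(\cdot,p)$ in direction $f$ is therefore
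\[
\frac1{120}\sum\Big(\frac{g^2}{r*p}+\frac{\check g^2}{r*\check p}\Big)-\sum\frac{0.01\,g^2}{0.3+0.1\,(r*p)}
\ \ge\ \Big(\frac4{120}-\frac1{30}\Big)\|g\|_2^2=0.
\]
So $\varphi$ is convex in $r$ and, by symmetry, in $p$. For constant $Q$, the left side of~\eqref{eq:zero} is $\varphi(p_{X_1},p_{X_2})-\E\varphi(p_{X_1|U},p_{X_2|V})$. Two applications of Jensen's inequality and an average over $Q$ prove~\eqref{eq:zero}. Each cited region bounds $R_1+R_2$ by an expression of this form. In~\cite{ZBN} it is the one with $U=(U_0,U_1)$ and $V=(V_0,V_1)$.
\end{proof}

\section{An Outer Bound for the Three-Band Model}\label{sec:outer}

We now derive an outer bound for a family of channels and show that a linear scheme nearly meets it. In this section, the next one, and their appendices, logarithms are to base $5$.

\begin{definition}
A \emph{probe system} consists of a finite set $\cA$ and, for each \emph{band} $i\in\{1,2,3\}$, a family $\cP_i$ of nonempty subsets of $\cA$, called \emph{probes}. Each $\phi\in\cP_i$ has a positive rational weight $\mu_i(\phi)$, and $\sum_i\sum_\phi\mu_i(\phi)=1$.
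\end{definition}

\begin{definition}
The \emph{three-band channel} of a probe system, with parameter $\kappa\in(0,1/2]$, is the following. Transmitter~1 sends $X=(X_{i,a})\in\F_5^{[3]\times\cA}$. Transmitter~2 sends $X'\in\F_5^{[3]\times\cA}$ and $M\in\F_5^3$. The state $S=(S_1,S_2,S_3)$ is i.i.d.\ over time and unknown to the transmitters. Its components are independent, with $S_i=\phi$ with probability $\kappa^3\mu_i(\phi)$ and $S_i=\emptyset$ otherwise. The outputs are $Y_1=Y_2=(T,T',S)$ and $Z$, where
\[
T=X+X',\qquad T_i'=M_i+\sum_{a\in S_i}X_{i,a},\qquad Z_{i,a}=X_{i,a}+iX'_{i,a}.
\]
\end{definition}

To use $T$ at its full secrecy rate, Transmitter~1 must fill all three bands with randomness that the receiver cannot decode. The probes turn this randomness into noise on the private link $M\to T'$. The noise costs less when probes in different bands, possibly at different times, read the same random symbol. The next definition measures this saving.

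\begin{definition}
An \emph{arrangement} of length $n$ is a family of vectors $v_{i,a,t}$, for $i\in[3]$, $a\in\cA$, $t\in[n]$, in a finite $\F_5$-vector space, such that the $n|\cA|$ vectors of each band are linearly independent. For $\phi\in\cP_i$ put $v_{i,\phi,t}=\sum_{a\in\phi}v_{i,a,t}$, and put $v_{i,\emptyset,t}=0$. A \emph{coincidence} is a pair of probes $(i,\phi,s)$, $(j,\psi,t)$ with $i<j$ whose vectors are proportional. Its weight is $\mu_i(\phi)\mu_j(\psi)$. The \emph{score} is the total weight of the coincidences divided by $n$, and $\val$ is the supremum of the scores of all arrangements.
\end{definition}

Within a band, probe vectors are nonzero and pairwise non-proportional. So each has at most one partner in each other band, and $\val\le1$.

The outer bound needs two lemmas. The first says that in a nearly optimal code, the undecodable randomness has about as much entropy as a subspace that fills every band. Here $X,X',T,Z$ denote blocks of length $n$.

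\begin{lemma}\label{lem:rigid}
There is an absolute constant $c$ with the following property. Let $(W_1,X)$ and $(W_2,X')$ be independent, let $W=(W_1,W_2)$, and put
\[
\eta=2n|\cA|-\mi(W;T)+2\mi(W;Z).
\]
Then $\eta\ge0$. Moreover, there are subspaces $N_w\subseteq\F_5^{[3]\times\cA\times[n]}$, each projecting surjectively onto every band, such that every linear map $\Psi$ satisfies
\[
\ent(\Psi X|W,T)\ge\E\dim\Psi N_W-c\eta.
\]
\end{lemma}

The second says that in a sparse sample, longer linear dependencies save no more than coincidences can.

\begin{lemma}\label{lem:sample}
Fix an arrangement of length $n$ and $\kappa\le1/2$. Let the $\Phi_{i,t}$ be independent, equal to $\phi$ with probability $\kappa\mu_i(\phi)$ and to $\emptyset$ otherwise. Let $L_i$ be the span of the vectors $v_{i,\Phi_{i,t},t}$, $t\in[n]$. Then
\[
\sum_{i<j}\E\dim(L_i\cap L_j)\le n(\kappa^2\val+100\kappa^3).
\]
\end{lemma}

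The lemmas are proved in Appendices~\ref{app:rigid} and~\ref{app:sample}.

\begin{theorem}\label{thm:expansion}
There is an absolute rational constant $\kappa_0>0$ such that every three-band channel with $\kappa\le\kappa_0$ satisfies
\[
\big|\,C_\Sigma-\big(2|\cA|+3-\kappa^3+\kappa^6\val\big)\big|\le101\kappa^7.
\]
\end{theorem}

\begin{proof}
\emph{Achievability:} Take an arrangement of length $n$ and score $\theta$, and put $d=n|\cA|$. A vector space over $\F_5$ is not the union of three proper subspaces, so a common complement of the spans of the three bands can be built one vector at a time. Passing to the quotient by it does not lower the score. We may thus assume that each band is a basis of $\F_5^d$.

Let $w_1,w_2\in\F_5^d$ be messages and $u,u'\in\F_5^d$ independent uniform vectors. The transmitters send
\[
X_{i,a,t}=\langle v_{i,a,t},\,u+iw_1\rangle,\qquad X'_{i,a,t}=\langle v_{i,a,t},\,u'+i^{-1}w_2\rangle.
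\]
Band $i$ of $Z$ is a function of $(u+w_2)+i(u'+w_1)$, so $Z$ is independent of $(w_1,w_2)$. Band $i$ of $T$ determines $w_2+i(u+u')+i^2w_1$. Interpolation at $i=1,2,3$ gives $w_1$ and $w_2$.

After removing $w_1$ from $T'$, the receiver sees $M$ plus the noise $(\langle v_{i,S_{i,t},t},u\rangle)_{i,t}$. Given $S$, this noise is uniform on a subspace whose dimension is the rank of the sampled probe vectors. The rank is at most the number of proportionality classes that are sampled. A class with $k\le3$ sampled members contributes $k-\binom k2+\binom k3$ to this number. Hence the expected rank is at most $n(\kappa^3-\kappa^6\theta+\kappa^9)$.

Over many independent blocks, an ordinary channel code therefore conveys a further message of Transmitter~2 through $M$ at any rate below $3-\kappa^3+\kappa^6\theta-\kappa^9$. Since $M$ does not affect $Z$, secrecy is perfect. Letting $\theta\to\val$ gives the lower bound.

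\emph{Converse:} Consider a sequence of reliable, weakly secure codes, and let $\eta$ and $N_w$ be as in Lemma~\ref{lem:rigid}. The state is independent of $(W,T)$, so Fano's inequality gives
\begin{align}
n(R_1+R_2)&\le\mi(W;T)+\mi(W;T'|T,S)+o(n)\nonumber\\
&\le2n|\cA|-\eta+3n-\ent(T'|W,T,S)+o(n).\label{eq:fano}
\end{align}

Generate the state in two stages. Draw $\Phi$ as in Lemma~\ref{lem:sample}, and let $O$ contain each pair $(i,t)$ independently with probability $p=\kappa^2$. Put $S_{i,t}=\Phi_{i,t}$ on $O$ and $S_{i,t}=\emptyset$ elsewhere. Let $G_{i,t}=\sum_{a\in\Phi_{i,t}}X_{i,a,t}$. For $J\subseteq[3]$, let $G_J$ collect the bands in $J$ and put $p_J=p^{|J|}(1-p)^{3-|J|}$. Since $T'$ equals $M$ outside $O$ and $M+G$ on $O$,
\begin{align}
\ent(T'|W,T,S)&\ge\ent(M_{O^c}|W,T,\Phi,O)+\ent(G_O|M,W,T,\Phi,O)\nonumber\\
&\ge(1-p)\ent(M|W,T)+\sum_{J\ne\emptyset}p_J\,\ent(G_J|M,W,T,\Phi).\label{eq:thin}
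\end{align}
The second line uses~\eqref{eq:shearer}, once for $M$ and then once for each band of $G$ conditionally on the other two.

The coordinate functionals restricted to $N_w$ form an arrangement, because $N_w$ projects onto each band. Let $L_i$ be the sampled spans of this arrangement, and put $r_J=\E\dim\sum_{i\in J}L_i$, averaging over $W$ and $\Phi$. Given $\Phi$, the vector $G_J$ is a linear function of $X$. Lemma~\ref{lem:rigid} therefore gives
\begin{equation}\label{eq:GJ}
\ent(G_J|M,W,T,\Phi)\ge r_J-c\eta-\ent(M|W,T).
\end{equation}
We have $\sum_ir_{\{i\}}=\kappa n$. Dropping the term $J=[3]$ and applying Lemma~\ref{lem:sample},
\begin{equation}\label{eq:ranks}
\sum_Jp_Jr_J\ge(p-p^3)\kappa n-p^2\sum_{i<j}\E\dim(L_i\cap L_j)\ge n(\kappa^3-\kappa^6\val-101\kappa^7).
\end{equation}
Since $\sum_{J\ne\emptyset}p_J\le3p$, inequalities \eqref{eq:fano}--\eqref{eq:ranks} yield
\begin{align*}
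n(R_1+R_2)\le{}&n\big(2|\cA|+3-\kappa^3+\kappa^6\val+101\kappa^7\big)\\
&-(1-3cp)\eta-(1-4p)\ent(M|W,T)+o(n).
\end{align*}
Both subtracted terms are non-negative if $\kappa_0^2\le\min\{1/4,1/(3c)\}$.
\end{proof}

\section{Uncomputability of the Secrecy Capacity}\label{sec:uncomputable}

An arrangement can identify the symbols of different bands through permutations of time. Suitable probes then test relations among these permutations, which leads to the following lemma.

\begin{lemma}\label{lem:val}
An algorithm computes from a Turing machine a probe system and rationals $\sigma,\gamma>0$ such that $\val=\sigma$ if the machine halts and $\val\le\sigma-\gamma$ otherwise.
\end{lemma}

The construction is given in Appendix~\ref{app:val}.

\begin{theorem}\label{thm:main}
An algorithm computes from a Turing machine a rational number $R$ and a discrete memoryless channel, with rational transition probabilities and $Y_1=Y_2$, such that
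\[
C_\Sigma\ge R+1\ \text{ if the machine halts},\qquad C_\Sigma\le R\ \text{ otherwise}.
\]
No algorithm approximates $C_\Sigma$ to within a fixed additive error, either for the two-multicast channel with confidential messages or for the two-user MAC-WTC.
\end{theorem}

\begin{proof}
Take the three-band channel of the probe system in Lemma~\ref{lem:val}, with $\kappa=\min\{\kappa_0,\gamma/404\}$. Theorem~\ref{thm:expansion} gives a rational lower bound on $C_\Sigma$ if the machine halts and a rational upper bound otherwise. The first exceeds the second by $\kappa^6(\gamma-202\kappa)\ge\kappa^6\gamma/2$. Grouping $k$ channel uses into one letter multiplies $C_\Sigma$ by $k$. A computable choice of $k$ makes the gap larger than $1$, or than any other prescribed constant. An approximation algorithm would thus decide the halting problem.
\end{proof}

\begin{definition}\label{def:formula}
A \emph{finite-letter description} is an algorithm that maps a channel with rational transition probabilities to finitely many finite systems of constraints with rational coefficients. Each system specifies finite alphabets for some random variables, polynomial equations for their joint pmf, and non-strict linear inequalities in $R_1$, $R_2$, and their joint entropies. The described region is the closed convex hull of the non-negative pairs that satisfy one of the systems.
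\end{definition}

This covers factorization conditions, Markov chains, and side conditions such as the one in~\cite[Theorem~1]{ZBN}. The number of auxiliary variables, their cardinalities, and the number of channel uses may be any computable functions of the channel.

\begin{corollary}\label{cor:formula}
No finite-letter description gives the secrecy capacity region of every channel with $Y_1=Y_2$.
\end{corollary}

\begin{proof}
Suppose that one does, and apply it to the channel of Theorem~\ref{thm:main}. The machine runs forever exactly when no system has a solution with $R+\frac12\le R_1+R_2\le|\mathcal Y_1|$. The largest violation of the constraints of a system is a computable function, with a computable modulus of continuity, on a compact polytope of pmfs and rates. If there is no solution, its minimum is positive, and evaluation on finer and finer grids eventually certifies this. Non-halting would then be semi-decidable, which it is not.
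\end{proof}

\begin{remark}
Some restriction like the one in Definition~\ref{def:formula} is needed, since formulas that quantify over unbounded auxiliary variables can express general capacity regions~\cite{LiFOTI}. The alphabets in Theorem~\ref{thm:main} grow with the machine. We do not settle the case of fixed alphabets or of a single transmitter, nor whether $C_\Sigma>0$ is decidable.
\end{remark}

\appendices

\section{Proof of Lemma~\ref{lem:hash}}\label{app:hash}

The left side equals $\E\log\big(N\sum_{t'}p(t'|Z)\ind\{h(t')=h(T)\}\big)$. By Jensen's inequality applied to $h$, this is at most $\E\log\big(1+\sum_lN_l\,p(f_l(T)|Z)\big)$. Finally, $1+\sum_lx_l\le\prod_l(1+x_l)$ for $x_l\ge0$.

\section{Proof of Theorem~\ref{thm:inner}}\label{app:inner}

Appending an independent uniform variable to a layer $L$, and adding its entropy to $s_L$, preserves \eqref{eq:dec} and~\eqref{eq:sec}. So we may assume that all $s_L\ge0$. Put $R_k=R_k'+R_k''$, fix $\epsilon>0$, and let all variables be i.i.d.\ over $n$ uses. Rounding changes rates by $o(1)$ and is ignored.

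\emph{Random Binning:} The \emph{argument} of layer $U_0$ is $u_0^n$, and that of $U_j$ is $(u_0^n,u_j^n)$ for $j=1,2$. The same convention applies to $V$. Give each argument of layer $L$ an independent uniform public index of rate $s_L+\epsilon$. Give each $u_0^n$ a further index $W_1'$ of rate $R_1'$, and each $v_0^n$ an index $W_2'$ of rate $R_2'$.

Draw independent uniform matrices $H_0,H_1,H_2$ over $\F$ with $n$ columns, whose outputs have rates $\max_j\ent(A+B|Q,Y_j)+\epsilon$, $R_1''$, and $R_2''$. Put
\[
\tilde W_1=(W_1',H_1A^n),\qquad\tilde W_2=(W_2',H_2B^n),
\]
and make $H_0A^n,H_2A^n,H_0B^n,H_1B^n$ public. Let $F$ consist of $Q^n$, all binning maps, and all public indices. Each index depends on the variables of one transmitter only. Hence $(\tilde W_1,X_1^n)$ and $(\tilde W_2,X_2^n)$ are independent given $F$.

\emph{Decoding:} Receiver $j$ knows $H_0(A^n+B^n)$ and recovers $A^n+B^n$ by Slepian--Wolf decoding, with vanishing error probability. Using the public indices, it then computes $H_1A^n$ and $H_2B^n$.

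Next it looks for sequences for $\cL_j$ that match the public indices and are jointly typical with $(A^n+B^n,Q^n,Y_j^n)$. For a candidate with wrong $(u_0^n,v_0^n)$, the layers with correct arguments form a rooted set $\cJ$ that does not contain $\{U_0,V_0\}$. For a small typicality parameter, there are at most $2^{n(\ent(\cL_j|\cJ,A+B,Q,Y_j)+\epsilon/2)}$ typical candidates with this $\cJ$. Each matches the indices with probability at most $2^{-n(s(\cL_j\setminus\cJ)+\epsilon)}$. By~\eqref{eq:dec}, $(U_0^n,V_0^n)$ is recovered with vanishing error probability. Thus $\ent(\tilde W_1,\tilde W_2|Y_j^n,F)=o(n)$.

\emph{Equivocation Calculation:} Let $h$ list all indices, public or not, and let $N$ be the number of possible lists. For two realizations of the source sequences, let $\cJ$ be the rooted set of layers whose arguments agree. Let $\Lambda$ be the space of pairs $(\alpha,\beta)$ for which $\alpha a^n+\beta b^n$ agrees. The differences in $a^n$ and in $b^n$ span a space of dimension $2-\dim\Lambda$. So $N$ times the collision probability equals
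\[
N_{\cJ,\Lambda}=2^{n\left(s(\cJ)+\epsilon|\cJ|+R'(\cJ)+(\rho+\epsilon)\dim\Lambda\right)}.
\]
Apply Lemma~\ref{lem:hash} with side information $(Q^n,Z^n)$ and one term for each $(\cJ,\Lambda)$. By~\eqref{eq:sec} and the law of large numbers, each term is at most $8n\epsilon+o(n)$. Subtracting the lengths of the other indices, we obtain $\delta=O(\epsilon)$ and a fixed $n$ with
\[
\ent(\tilde W_{\mathcal K}|Z^n,F)>n\Big(\sum_{k\in\mathcal K}R_k-\delta\Big),\qquad\ent(\tilde W_1,\tilde W_2|Y_j^n,F)<n\delta,
\]
for all nonempty $\mathcal K\subseteq\{1,2\}$ and $j=1,2$.

\emph{Conversion to a Channel Code:} Repeat the construction $m$ times independently. If $R_k=0$, then $\tilde W_k$ is constant and is omitted. Otherwise take $\epsilon$ so small that $R_k>2\delta$. Randomly bin $\tilde W_k^m$ into a message $W_k$ of $mn(R_k-2\delta)$ bits and a public index of $mn\delta$ bits. Both receivers recover the messages by the Slepian--Wolf theorem.

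Apply Lemma~\ref{lem:hash} to the new indices, with side information $(Z^{mn},F^m)$ and one term for each $\mathcal K$. The rate inequalities are now strict, so the Chernoff bound makes every term exponentially small in $m$. By the inequalities of Pinsker and Markov, we can fix all public variables and binning maps so that two properties hold. The error probability vanishes, and $(W_1,W_2)$ is exponentially close in total variation to being uniform and independent of $Z^{mn}$.

Under this conditioning the transmitters remain independent and the channel law is unchanged. Let encoder $k$ draw its input from the conditional pmf given $W_k$. Making the messages exactly uniform changes the joint pmf by an exponentially small amount. Since the alphabets grow only exponentially in $m$, continuity of entropy gives $\mi(W;Z^{mn})\to0$. Letting $\epsilon\to0$ completes the proof.

\section{Proof of Lemma~\ref{lem:rigid}}\label{app:rigid}

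We first restate Fact~\ref{fact:pfr}. For $X,X',N,U$ as there,
\[
2\Delta[X;U]=\ent(X\bmod N)+\mi(U;X+U),
\]
and likewise for $X'$. Let $\Psi$ be linear and $z\in\F_5$. Then $\ent(\Psi(X+zX'))$ is at most $\dim\Psi N+\ent(X\bmod N)+\ent(X'\bmod N)$. It is also at least
\[
\ent(\Psi X)=\ent(\Psi(X+U))-\mi(U;\Psi(X+U))\ge\dim\Psi N-\mi(U;X+U).
\]
Hence one subspace $N$ satisfies, for all $\Psi$ and $z$,
\begin{equation}\label{eq:pfr}
\big|\ent(\Psi(X+zX'))-\dim\Psi N\big|\le4c_0\Delta[X;X'].
\end{equation}

Now take the variables of the lemma. Put $d=n|\cA|$, and let $\Pi_i$ be the projection onto band $i$. Since $\Pi_1Z=\Pi_1T$,
\[
\mi(W;T)-\mi(W;Z)\le\ent(T|Z)\le2d.
\]
Thus $\eta\ge\mi(W;Z)\ge0$, and both $\ent(T|Z)$ and $\mi(W;T)$ are at least $2d-\eta$. The inputs are independent given $W$, and $\ent(T)\le3d$, so
\[
\max\{\ent(X|W),\ent(X'|W)\}\le\ent(T|W)\le d+\eta.
\]
Together with $Z$, either input determines $T$. For $V\in\{X,X'\}$ it follows that
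\[
2d-\eta\le\ent(V)\le\ent(Z)\le\ent(X|W)+\ent(X'|W)+\eta\le2d+3\eta.
\]
In particular, $\ent(X|W)$ and $\ent(X'|W)$ are at least $d-3\eta$. Therefore
\begin{gather}
\ent(T)=\mi(W;T)+\ent(T|W)\ge3d-4\eta,\label{eq:Tfull}\\
\mi(X;T|W)=\ent(T|W)-\ent(X'|W)\le4\eta.\label{eq:hidden}
\end{gather}
Let $X''=Z-X$, which is $X'$ with band $i$ multiplied by $i$. Let $\Delta_w$ be the value of $\Delta[X;X']$ given $W=w$. The same inequalities give $\Delta[X;X'']\le4\eta$ and $\E\Delta_W\le4\eta$.

All implied constants below are absolute. Apply~\eqref{eq:pfr} to $(X,X'')$ with $\Psi=\Pi_i$, once with $z=1$ and once with $z=i^{-1}$. With~\eqref{eq:Tfull}, this gives
\[
\ent(\Pi_iZ)\ge\ent(\Pi_iT)-O(\eta)\ge d-O(\eta).
\]
Since $\mi(W;Z)\le\eta$, also $\ent(\Pi_iZ|W)\ge d-O(\eta)$.

Next apply~\eqref{eq:pfr} to $(X,X')$ given $W=w$, obtaining subspaces $N_w'$. The choice $z=i$ gives $\E\dim\Pi_iN_W'\ge d-O(\eta)$. The choice $z=0$ gives $\ent(\Psi X|W)\ge\E\dim\Psi N_W'-O(\eta)$ for every $\Psi$. Enlarge $N_w'$ by at most $\sum_i(d-\dim\Pi_iN_w')$ dimensions to a subspace $N_w$ that projects onto every band. This raises $\E\dim\Psi N_W'$ by $O(\eta)$. By~\eqref{eq:hidden}, conditioning on $T$ lowers $\ent(\Psi X|W)$ by at most $4\eta$, which proves the lemma.

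\section{Proof of Lemma~\ref{lem:sample}}\label{app:sample}

Fix $i<j$. The nonzero sampled vectors of band $j$ are linearly independent. When they are added to $L_i$ one at a time, exactly $\dim(L_i\cap L_j)$ of them fail to raise the dimension. Each such vector lies in the span of $L_i$ and the vectors of band $j$ sampled at other times. That span is independent of the probe $\Phi_{j,t}$ in question, and it equals $L_i+L_j$ when $\Phi_{j,t}=\emptyset$. Hence
\begin{equation}\label{eq:first}
\E\dim(L_i\cap L_j)\le\frac\kappa{1-\kappa}\sum_{\psi,t}\mu_j(\psi)\,\Prob\big(\Phi_{j,t}=\emptyset,\ v_{j,\psi,t}\in L_i+L_j\big).
\end{equation}

\emph{Revealing a Few Probes:} This step is in the spirit of pinning arguments~\cite{Montanari}. For $J\subseteq[n]$, let $E_{i,J}$ be the span of all vectors of band $i$ at times in $J$. Reveal all probes of band $j$, and start with $D=L_j$ and $J=[n]$. While $D\cap E_{i,J}\ne0$, take the least $s\in J$ at which some vector of this intersection has a nonzero component. Remove $s$ from $J$, reveal $\Phi_{i,s}$, and add its vector to $D$.

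Suppose that the process takes $k$ steps and reveals $h$ nonempty probes of band $i$. Each removal lowers $\dim(D\cap E_{i,J})$, and each nonempty probe raises it by at most one. So $k\le\dim L_j+h$. Each revealed probe is nonempty with conditional probability at most $\kappa$, so $\E h\le\kappa\E k$. As $\E\dim L_j\le\kappa n$, we get
\[
\E k\le2\kappa n,\qquad\E h\le2\kappa^2n,\qquad\E\dim D\le2\kappa n.
\]

Condition on the whole process. The probes $\Phi_{i,s}$, $s\in J$, are still independent with their original law. Their vectors and $D$ span $L_i+L_j$, and $D\cap E_{i,J}=0$. Consider $v=v_{j,\psi,t}$ with $\Phi_{j,t}=\emptyset$. It can lie in $L_i+L_j$ only if $v\equiv\sum_{s\in J}x_s$ modulo $D$ with $x_s\in E_{i,\{s\}}$, and then the $x_s$ are unique. There are three cases.
\begin{itemize}
\item All $x_s$ vanish. For each $\psi$ this happens for at most $h$ values of $t$, since these vectors are independent modulo $L_j$ and $\dim(D/L_j)\le h$.
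\item At least two $x_s$ are nonzero. Then $v\in L_i+L_j$ has probability at most $\kappa^2$.
\item Exactly one $x_s$ is nonzero. The probability is zero unless $x_s$ is proportional to some $v_{i,\phi,s}$, and then it is $\kappa\mu_i(\phi)$. In that case we \emph{mark} the pair $(i,\phi,s),(j,\psi,t)$.
\end{itemize}
Let $\Sigma_{ij}$ be the sum of $\mu_i(\phi)\mu_j(\psi)$ over marked pairs. From~\eqref{eq:first},
\begin{equation}\label{eq:second}
\E\dim(L_i\cap L_j)\le\frac{\kappa^2}{1-\kappa}\big(\E\Sigma_{ij}+3\kappa n\big).
\end{equation}

\emph{From Marked Pairs to Coincidences:} Let $D^*$ be the sum of the three final spaces $D$, so that $\E\dim D^*\le6\kappa n$. For each band $i$, remove at most $\dim D^*$ times to obtain a set $J_i$ with $D^*\cap E_{i,J_i}=0$. Pass to the quotient by $D^*$, and replace the vectors at removed times by new independent vectors. The result is an arrangement, in which every marked pair with $s\in J_i$ and $t\in J_j$ is a coincidence.

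For fixed $i<j$, each $(j,\psi,t)$ is in at most one marked pair. So the marked pairs with $t\notin J_j$ weigh at most $\dim D^*$. Each $(i,\phi,s)$ is in at most one marked pair with $t\in J_j$, because the probe vectors of band $j$ at those times are nonzero and pairwise non-proportional modulo $D^*$. So the marked pairs with $s\notin J_i$ and $t\in J_j$ also weigh at most $\dim D^*$. Consequently $\sum_{i<j}\Sigma_{ij}\le n\val+6\dim D^*$. Summing~\eqref{eq:second} and using $\val\le1$ and $\kappa\le1/2$,
\[
\sum_{i<j}\E\dim(L_i\cap L_j)\le\frac{\kappa^2n}{1-\kappa}(\val+45\kappa)\le n(\kappa^2\val+92\kappa^3).
\]

\section{Proof of Lemma~\ref{lem:val}}\label{app:val}

Take $(K,\mathcal D,\lambda)$ from Fact~\ref{fact:tests}. By adding to $K$ elements that the rejection rule ignores, we may assume that $|K|\ge3$ and that $K$ contains the identity $e$. Put $m=|K|^2$ and adjoin new free generators $\xi_1,\dots,\xi_m$. In the enlarged free group, let $\mathcal B$ be the ball of radius $r$ about $e$, where $r$ is so large that $\mathcal B$ contains every set $\xi_jK$.

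\emph{Construction:} A \emph{type} is a pair $\tau=(g,h)\in\mathcal B^2$, and $\cA=\mathcal B^2\times[m]$. There are three kinds of probes.
\begin{itemize}
\item \emph{Links.} Distinct types $(g,h)$ and $(g',h')$ are linked in bands $1,2$ if $g=g'$, in bands $1,3$ if $h=h'$, and in bands $2,3$ if $hg^{-1}=h'g'^{-1}$. At most one of these conditions holds. For each linked pair $\tau,\tau'$ and each $j\in[m]$, the set $\{(\tau,j),(\tau',j)\}$ is a probe in those two bands.
\item \emph{Checks.} For $j\in[m]$ and $\mathbf k\in[m]^K$, let $\chi(j,\mathbf k)=\{((\xi_jw,e),k_w):w\in K\}$. Band~1 has the probes $\chi(j,(j,\dots,j))$. Band~2 has all probes $\chi(j,\mathbf k)$ with $\{w:k_w=k_e\}\in\mathcal D$.
\item \emph{Singletons.} Every set $\{(\tau,j)\}$ is a probe in all three bands.
\end{itemize}
Links and checks have weight $1$. Let $P$ be their total number over the three bands, and put $b=4P$. Singletons of type $\tau$ have weight $b_\tau$, where the $b_\tau$ are distinct positive multiples of $b$. We normalize the weights at the end.

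For an arrangement of length $n$, put $\Omega=[m]\times[n]$, and write $v_{i,\tau,\omega}$ for $v_{i,(\tau,j),t}$ when $\omega=(j,t)$. For permutations of $\Omega$, let $\dist$ count the points at which they differ. This metric is invariant under left and right composition.

A \emph{gluing} is a choice of permutations $\alpha_\tau,\beta_\tau$ of $\Omega$ for each type. It defines the arrangement
\[
v_{1,\tau,\omega}=v_{2,\tau,\alpha_\tau\omega}=v_{3,\tau,\beta_\tau\omega},
\]
with independent vectors for distinct $(\tau,\omega)$. In a gluing, coinciding probes involve the same set of types. A linked pair yields $mn$ coincidences, less
\[
\dist(\alpha_\tau,\alpha_{\tau'}),\qquad\dist(\beta_\tau,\beta_{\tau'}),\qquad\text{or}\qquad\dist(\beta_\tau\alpha_\tau^{-1},\beta_{\tau'}\alpha_{\tau'}^{-1}),
\]
for bands $1,2$, bands $1,3$, or bands $2,3$, respectively. The check of band~1 at $\omega=(j,t)$ has a partner exactly when
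\begin{equation}\label{eq:check}
\alpha_{(\xi_jw,e)}\,\omega=(k_w,t')\ \text{ for all }w\in K,\quad\text{with one }t'\text{ and }\{w:k_w=k_e\}\in\mathcal D.
\end{equation}
Let $f$ be the sum of these distances over all linked pairs, plus the number of points that violate~\eqref{eq:check}. If there are $\ell$ linked pairs, the coincidences of the gluing have total weight
\begin{equation}\label{eq:total}
n\sigma_0-f,\qquad\text{where }\sigma_0=m\Big(3\sum_\tau b_\tau^2+\ell+1\Big).
\end{equation}

\emph{Gluings Are Optimal:} Take any arrangement of length $n$. A \emph{defect} consists of a singleton at some time and another band in which it has no partner of the same type. Let $E$ be the number of defects. Give each singleton of type $\tau$ a budget of $b_\tau^2/2$ for each other band. The budgets add up to $3mn\sum_\tau b_\tau^2$.

A coincidence of singletons of equal type uses both budgets exactly. For unequal types, both ends are defects and
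$b_\tau b_{\tau'}\le(b_\tau^2/2-b^2/4)+(b_{\tau'}^2/2-b^2/4)$.
A singleton whose partner is a link or a check, or which has no partner, earns at most $b_\tau\le b_\tau^2/2-b^2/4$. So the coincidences involving singletons weigh at most $3mn\sum_\tau b_\tau^2-Eb^2/4$.

The singletons without defects form proportional triples of equal type, with one member in each band. These triples define partial bijections of $\Omega$, which we extend to a gluing. By linear independence within each band, a coincidence between links or checks made of such singletons is also a coincidence of the gluing. There are at most $2PE$ other coincidences between links or checks, each of weight $1$. Since $b^2/4\ge2P$, the gluing scores at least as much as the arrangement. It remains to study the infimum of $f/n$ over gluings.

\emph{From Actions to Gluings:} Let $\pi$ be an action of the original free group on a set $\Omega_0$ of size $n$, with a fraction $\epsilon$ of rejected points. Write $K\omega=\{\pi_w\omega:w\in K\}$. Each $K\omega$ meets $K\omega'$ for at most $|K|(|K|-1)<m$ other points $\omega'$. So there is a coloring $c:\Omega_0\to\mathbb Z_m$ in which distinct points of equal color have disjoint sets $K\omega$.

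Take $m$ disjoint copies of the action, and color the $i$th copy by $c+i$. The disjointness property persists, and every color now occurs $n$ times. Identify the union with $\Omega=[m]\times[n]$ so that the first coordinate is the color. For fixed $j$, the $n$ sets $K(j,t)$ are disjoint and have at most $m$ elements each. Hence some permutation $\pi_{\xi_j}$ of $\Omega$ maps $K(j,t)$ into $[m]\times\{t\}$ for every $t$.

This extends $\pi$ to the enlarged free group. Put $\alpha_{(g,h)}=\pi_g$ and $\beta_{(g,h)}=\pi_h$. All distances for linked pairs vanish, and~\eqref{eq:check} fails only at rejected points. Thus $f=\epsilon mn$. If the machine halts, then $\inf f/n=0$.

\emph{From Gluings to Actions:} Given a gluing, define for $g,h\in\mathcal B$
\[
\tilde\alpha_g=\alpha_{(e,e)}^{-1}\alpha_{(g,e)},\qquad\tilde\beta_h=\beta_{(e,e)}^{-1}\beta_{(e,h)}.
\]
The first two kinds of links give $\dist(\alpha_{(g,h)},\alpha_{(g,e)})\le f$ and $\dist(\beta_{(g,h)},\beta_{(e,h)})\le f$. With the third kind, this yields
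\[
\dist(\tilde\beta_h\tilde\alpha_g^{-1},\tilde\beta_{h'}\tilde\alpha_{g'}^{-1})\le5f\qquad\text{whenever }hg^{-1}=h'g'^{-1}.
\]
Comparing $(g,g)$ with $(e,e)$ gives $\dist(\tilde\beta_g,\tilde\alpha_g)\le5f$. For a generator $s$ with $g,sg\in\mathcal B$, comparing $(g,sg)$ with $(e,s)$ gives $\dist(\tilde\beta_{sg},\tilde\beta_s\tilde\alpha_g)\le5f$. Therefore
\[
\dist(\tilde\alpha_{sg},\tilde\alpha_s\tilde\alpha_g)=\dist(\tilde\alpha_s^{-1}\tilde\alpha_{sg},\tilde\alpha_g)\le15f.
\]
Define an action on $\Omega$ by $\pi_s=\tilde\alpha_s$ for all generators $s$. Induction on word length gives $\dist(\tilde\alpha_g,\pi_g)\le15rf$ for all $g\in\mathcal B$.

All but at most $f+15rm|K|f\le16rm|K|f$ points $\omega$ satisfy~\eqref{eq:check} and have $\tilde\alpha_{\xi_jw}\omega=\pi_{\xi_j}\pi_w\omega$ for all $j\in[m]$ and $w\in K$. At such a point, $k_w=k_e$ holds exactly when $\pi_w\omega=\omega$, so $\omega$ is not rejected. If the machine does not halt, at least $\lambda mn$ points are rejected. Then $f/n\ge\lambda/(16r|K|)$.

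Finally, divide all weights by their sum $b_{\rm tot}$. By~\eqref{eq:total}, the lemma holds with $\sigma=\sigma_0/b_{\rm tot}^2$ and $\gamma=\lambda/(16r|K|b_{\rm tot}^2)$.

\end{document}
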